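\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,slashed}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\ve}{\varepsilon}
\newcommand{\sn}{\slashed\nabla}
\newcommand{\env}{\mathfrak g}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tdiv}{\operatorname{div}_{\rm tan}}
\newcommand{\Div}{\operatorname{Div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\car}[1]{\|#1\|_{\mathscr C}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\sh}{\widehat\Delta}
\newcommand{\VT}{{}^{\rm V}\mathbf T}
\newcommand{\eg}{e_{\rm g}}
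\newcommand{\bj}{\mathbf j}
\newcommand{\bu}{\mathbf u}

\begin{document}

\title[Uniformly stable open cosmologies]{Uniformly stable open cosmologies with collisionless charged matter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Milne model and the open Friedmann--Lema\^itre--Robertson--Walker (FLRW) universes with collisionless matter are nonlinearly future stable, as solutions to the Einstein--Vlasov--Maxwell system, under perturbations which are merely small in a uniform $C^k$-norm. No decay at spatial infinity, integrability, symmetry or compactness is assumed, and the admissible size of the perturbation does not depend on the spatial manifold. The result is new also in vacuum. Such perturbations need not decay in time, so the nonlinear terms are not integrable. They are controlled by a Carleson estimate along null hypersurfaces, a divergence structure in the borderline terms and a stopping time argument.
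\end{abstract}
\maketitle

\section{Introduction}
A cosmological model is meant to describe a universe which is nearly homogeneous and isotropic around every observer. The deviations are small everywhere, but they have no reason to fall off with distance. With a positive cosmological constant this makes no difference, since horizons localize the problem, and future stability holds regardless of the spatial topology \cite{Ri}. Without one, an observer eventually sees arbitrarily distant regions. The known stability theorems then impose a global restriction: space is a fixed compact manifold, as in \cite{AM11,BFW}, or the perturbation decays at infinity. In this paper we remove that restriction for universes of negative spatial curvature.

\subsection{The Einstein--Vlasov--Maxwell system}
We consider finitely many species of massive particles with charge-to-mass ratios $q_i$, in a spacetime with metric $\mathbf h$ and connection $D$. Each species has a mass density $f_i\ge0$ on the bundle of future unit timelike vectors $p$, which is constant along the trajectories $D_pp^a=q_iF^a{}_bp^b$. The remaining equations of the Einstein--Vlasov--Maxwell system (EVMS) are
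\begin{equation}\label{EVM}
\begin{gathered}
\Ric[\mathbf h]_{ab}-\tfrac12{\rm R}[\mathbf h]\mathbf h_{ab}=F_{ac}F_b{}^c-\tfrac14\mathbf h_{ab}F_{cd}F^{cd}+\VT_{ab},\\
dF=0,\qquad D^aF_{ab}=-J_b,
\end{gathered}
\end{equation}
where $\VT_{ab}=\sum_i\int f_ip_ap_b$ and $J_a=\sum_iq_i\int f_ip_a$. On a closed manifold the total charge must vanish, which is why we allow several species.

\subsection{Background spacetimes}
Every complete 3-manifold $(M,g_{\rm hyp})$ of curvature $-1$ gives a Milne model $-dt^2+t^2g_{\rm hyp}$. It is the late-time limit of the open FLRW universes. For a fixed closed $M$, its stability is due to Andersson and Moncrief \cite{AM04,AM11} in vacuum. This was extended to Vlasov matter in \cite{AF}, to Maxwell fields in \cite{BFK}, and to the EVMS by Barzegar and Fajman \cite{BF}, whose work is our starting point. For $M=\mathbb H^3$, stability is known for conformally regular data \cite{Fr} and for perturbations in global Sobolev spaces \cite{WY}.

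In all these results the perturbation of the geometry decays in time. Bounded perturbations behave differently. The vacuum plane waves
\begin{equation}\label{plane}
-dt^2+t^2dr^2+(te^{-r})^{2p_1}dx^2+(te^{-r})^{2p_2}dy^2,\qquad p_1^2+p_2^2=p_1+p_2,
\end{equation}
approach the Milne model as $(p_1,p_2)\to(1,1)$, but their ratio of shear to expansion is constant. This is the phenomenon behind the theorem of Collins and Hawking \cite{CH} that open universes do not in general isotropize. One can therefore ask only whether small deviations remain small. This has been studied for homogeneous perturbations \cite{BS}, and inhomogeneous perturbations of plane waves are discussed in \cite{HC}. To our knowledge the nonlinear problem without symmetry has been open, even in vacuum.

\subsection{Main result}
We use Gaussian coordinates, $\mathbf h=-dt^2+t^2g(t)$, and put $\Sigma=\frac12t\partial_tg$. Let $E$ and $B$ be the electric and magnetic fields, with orthonormal components multiplied by $t$. Initial data $(g,\Sigma,E,B,f_i)$ satisfying the constraints are given at $t=1$. We call them \emph{regular} if they are smooth, $g$ is complete, the momentum support is bounded, and each covariant derivative of $\Ric[g],\Sigma,E,B,f_i$ is bounded. We write $\nabla_x$ and $\nabla_p$ for the horizontal and vertical derivatives on $TM$.

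\begin{thm}\label{thm}
There are $\delta_0,C>0$, depending only on the $q_i$, with the following property. Let $M$ be any connected 3-manifold. Consider regular initial data on $M$ with $\supp f_i\subset\{|p|\le r\}$, where $0<r\le\delta\le\delta_0$, such that everywhere
\begin{equation}\label{data}
\sum_{j\le12}\big|\nabla^j(\Ric[g]+2g,\Sigma,E,B)\big|\le\delta,\qquad
\sum_{j+l\le12}r^{3+l}|\nabla_x^j\nabla_p^lf_i|\le\delta^2 .
\end{equation}
\begin{enumerate}
\item[(i)] The maximal future development is $[1,\infty)\times M$ in Gaussian coordinates, and it is future causally geodesically complete.
\item[(ii)] On all of $[1,\infty)\times M$,
\begin{equation}\label{concl}
\sum_{j\le8}\big|\nabla^j(\Ric[g]+2g,\Sigma,E,B)\big|\le C\delta .
\end{equation}
The particles have speed at most $C\delta$ and energy density at most $C\delta^2t^{-3+C\delta}$.
\item[(iii)] If $M$ is closed, the left-hand side of \eqref{concl} is $O(t^{-1+C\delta})$, with an implicit constant depending on the solution, and $g(t)$ converges to a hyperbolic metric.
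\end{enumerate}
\end{thm}

For a homogeneous background the amount of matter need not be small.

\begin{cor}\label{cor}
Fix a slice of an expanding open FLRW solution of the EVMS with smooth, compactly supported momentum distributions, and a ball containing their supports. There is an integer $k$, and for each $\epsilon>0$ a number $\delta>0$, such that the following holds on every complete hyperbolic 3-manifold. Regular data which are uniformly $\delta$-close in $C^k$ to the FLRW data, with momenta in the given ball, have a future complete development. In it the shear, the Weyl tensor and $F$, normalized by the expansion of the Gaussian slices, are everywhere smaller than $\epsilon$.
\end{cor}

\begin{rem}
\begin{enumerate}
\item Theorem~\ref{thm} covers $\mathbb H^3$, manifolds with cusps and manifolds of infinite topological type. No reference metric occurs in it. For closed $M$ it gives the stability statement of \cite{BF} with a threshold independent of the volume and the injectivity radius, at the price of more derivatives.
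\item The plane waves \eqref{plane} show that \eqref{concl} cannot be improved to decay. They also show that $g(t)$ need not stay close to any fixed metric.
\item For Minkowski space the borderline decay rate has been studied by Shen \cite{Sh1,Sh2}. There each derivative gains a power of the radius, so the data are smooth on the scale of a whole sphere. In our setting a sphere of radius $\rho$ consists of about $e^{2\rho}$ unit cells, and the data may vary from cell to cell.
\end{enumerate}
\end{rem}

\subsection{Aspects of the proof}
In the time $T=\log t$, expansion damps the curvature energy by $e^{-2T}$, while the volume in the past of an observer grows like $e^{2T}$. These factors cancel. An error of relative size $\ve$ per unit time would therefore produce growth $e^{C\ve T}$ and end the argument.

We foliate spacetime by null hypersurfaces with nearly horospherical sections. The components that survive for a plane wave adapted to this foliation are called \emph{bad}, and the others \emph{good}. Good components are square integrable along the null hypersurfaces, on average over the generators. This is analogous to the Carleson estimate for the gradient of a bounded harmonic function \cite{FS}; for such norms in a critical evolution problem see \cite{KT}. It controls all errors with two good factors.

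The \emph{borderline terms} have only one good factor. We show that this factor is a divergence along the null hypersurfaces, up to integrable terms, and integrate by parts. Two terms of top order resist this. One describes the conversion between gravitational and electromagnetic waves, and it cancels. The other is the frequency shift along the generators, which we absorb into a weight. This weight is unbounded on exceptional generators. It behaves like a martingale, however, and a stopping time argument shows that those generators have small measure.

The use of the Gaussian gauge follows \cite{WY}, and the recovery of a derivative for the matter is modelled on the treatment of dust in \cite{HS}. We also use the signature calculus of \cite{CK}, a ghost weight \cite{Al}, and the iteration of Rubio de Francia \cite{RdF}.

\subsection{Organization of the paper}
Section~\ref{S2} fixes the gauge, the norms and the bootstrap assumption. Section~\ref{S3} reduces the problem to a bound on the local energy. Section~\ref{S4} introduces the null foliation and proves the divergence structure, and Section~\ref{S5} contains the stopping time argument. The weighted energy estimate is proved in Section~\ref{S6} and closed in Section~\ref{S7}. The main results follow in Section~\ref{S8}.

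\section{Preliminaries}\label{S2}
\subsection{Notation and gauge}
By uniqueness we may pass to the universal cover. Thus $M$ is simply connected, except in Section~\ref{Sdecay}. Put $T=\log t$, $S=\partial_T$ and $\langle\cdot,\cdot\rangle=t^{-2}\mathbf h=-dT^2+g$. Let $\nabla$ and $dx$ be the connection and the volume form of $g$. For spatial vector fields $X,Y$ let $\nabla_TY=[S,Y]+\Sigma Y$, so that $\nabla_Tg=0$. Then
\begin{equation}\label{conn}
\begin{gathered}
D_SS=S,\qquad D_XS=X+\Sigma X,\qquad D_SY=Y+\nabla_TY,\\
D_XY=\nabla_XY+\langle X+\Sigma X,Y\rangle S .
\end{gathered}
\end{equation}
With $\mathbf R(X,Y)=[D_X,D_Y]-D_{[X,Y]}$ it follows that
\begin{equation}\label{riccati}
(\nabla_T+1)\Sigma+\Sigma^2=\mathbf R(S,\cdot)S .
\end{equation}
We assign \emph{dimension} $1$ to $F$ and dimension $2$ to $\mathbf R$, $\VT$ and $J$. Each derivative $D$ adds one. A field of dimension $d$ is always measured by $t^d$ times its components in an $\mathbf h$-orthonormal frame containing $\partial_t$. The Gauss and Codazzi equations express $\Ric[g]+2g+O(\Sigma)$ and $\nabla_i\Sigma_{jk}-\nabla_j\Sigma_{ik}$ by such components of $\mathbf R$.

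With $\mathcal B_\rho(x)$ denoting the balls of $g(T)$, we use the uniformly local norms
\[
\|X\|_j=\sup_{x\in M}\|X\|_{H^j(\mathcal B_1(x))}.
\]
All slices will be Hadamard manifolds of curvature close to $-1$, so Sobolev and interior elliptic estimates hold with uniform constants. Unless stated otherwise, $C$ and $\lesssim$ depend only on the $q_i$.

\subsection{Background geometry}
\begin{lem}\label{Lbus}
Let $(M,g)$ be complete and simply connected, with all derivatives of the curvature bounded. Let $k\le12$, and suppose $|\nabla^j(\Ric+2g)|\le\ve\ll1$ for $j\le k$. Then there are a function $v$ with $|\nabla v|=1$ and an orthonormal frame $e_a$ such that
\[
|\nabla^j(\nabla^2v-g+dv\otimes dv)|\lesssim\ve,\qquad|\nabla^{j+1}e_a|\lesssim1\qquad(j\le k).
\]
Their higher derivatives are bounded.
\end{lem}
\begin{proof}
Let $s$ be the distance from a point and $X=\nabla^2s-g+ds\otimes ds$. Then $X\ge-C\ve$ and $\nabla_sX+2X+X^2=O(\ve)$. Commuting with $\nabla$ produces terms of lower order and terms with the coefficient $\nabla^2s\ge0$, which add to the damping. By induction $|\nabla^jX|\lesssim\ve+e^{-s}$ for $s\ge1$. Sending the point to infinity gives a Busemann function $v$.

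Let $e_a$ be parallel along the rays from a fixed point. Its connection form $\omega$ satisfies
\[
\nabla_s\omega+\omega\circ(I+X)=\operatorname{Riem}[g](\partial_s,\cdot).
\]
The same induction bounds its derivatives.
\end{proof}

\subsection{Vlasov matter}
We decompose each species into cold streams. For $\lambda\in\mathbb R^3$ with $|\lambda|\le r$, let the unit vector field $\bu=t^{-1}(u^0S+P)$ and the function $N$ solve
\[
D_\bu\bu^a=q_iF^a{}_b\bu^b,\qquad D_a\Big(\frac{N\bu^a}{t^3u^0}\Big)=0,
\]
with $P=\lambda^ae_a$ and $N=f_i(x,\lambda^ae_a)$ at $T=0$. Writing $\hat P=P/u^0$ and $\mathcal D=\nabla_T+\nabla_{\hat P}$, these equations read
\begin{equation}\label{stream}
(\mathcal D+1)P=-\Sigma P+q_i(E+\hat P\times B),\qquad
\mathcal DN=-(\tr\Sigma+\dv\hat P)N .
\end{equation}
Each stream is a measure solution of the Vlasov equation, which is linear in $f_i$. Hence, as long as the streams are smooth,
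\begin{equation}\label{super}
\VT=\sum_i\int\frac{N}{t^3u^0}\,\bu\otimes\bu\,d\lambda,\qquad
J=\sum_iq_i\int\frac{N}{t^3u^0}\,\bu\,d\lambda .
\end{equation}

\subsection{Curvature and Maxwell field}
Let $\Psi$ and $\phi$ be the Weyl and Maxwell spinors. We normalize $\phi$ so that the Maxwell part of the Ricci spinor is $\phi\bar\phi$. Let $U_n^{\rm W}$ ($n\ge0$) and $U_n^{\rm F}$ ($n\ge-1$) be the totally symmetric parts of $D^n\Psi$ and $D^{n+1}\phi$. Either is denoted by $U_n$. It has \emph{order} $n$, dimension $n+2$ and $2n+4$ spinor indices.

A \emph{matter term} is a product which has $\VT$, $J$ or one of their derivatives as a factor. The Bianchi, Maxwell and Ricci identities remove every contraction from $D^n\Psi$ and $D^n\phi$. This is the theory of exact sets of fields \cite[\S5.10]{PR}, and it gives
\begin{equation}\label{exact}
DU_n=U_{n+1}+Q,\qquad\Box U_{n-1}=Q .
\end{equation}
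Here $Q$ stands for a universal covariant expression of dimension $n+3$. It consists of matter terms and of products of at least two of the $U_j,\bar U_j$ with $j\le n$. In particular both spinor divergences of $U_n$ are of the form $Q$. The energy density and the local energy are
\[
e=\sum_{n\le10}\big(|U_n^{\rm W}|^2+|U_n^{\rm F}|^2\big),\qquad
\mathcal E(T)^2=\sup_x\int_{\mathcal B_1(x)}e\,dx .
\]

\subsection{Smallness}
We define
\[
\mathcal N=\|\Ric[g]+2g\|_{10}+\|(\Sigma,E,B)\|_{11}+\sup_{i,\lambda}\|P\|_{12}
+\Big(e^{-T/2}\sum_i\int\|N\|_{11}d\lambda\Big)^{1/2}.
\]
By \eqref{data} and Lemma~\ref{Lbus}, at $T=0$ we have $\mathcal N\lesssim\delta$, and $e\lesssim\delta^2$ pointwise. Our bootstrap assumption is
\begin{equation}\label{boot}
\mathcal N\le\ve\quad\text{on }[0,T_*],\qquad\text{where }\delta\le\ve\ll1 .
\end{equation}
It is in force in Sections~\ref{S3}--\ref{S7}, and no constant there depends on $T_*$. Eliminating time derivatives by the equations and using \eqref{super}, we obtain
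\begin{equation}\label{crude}
\|U_n\|_{10-n}\lesssim\ve,\qquad
\|\text{matter term of dimension }d\|_{13-d}\lesssim\ve^2e^{-T/2}.
\end{equation}
Conversely, \eqref{exact} and \eqref{conn} give
\begin{equation}\label{converse}
\|\mathbf R\|_{10}+\|(E,B)\|_{11}\lesssim\mathcal E+\ve^2 .
\end{equation}

\subsection{Local existence}
We use the classical local theory for the EVMS \cite{BCB}; see also \cite{Ri}. Smooth data with bounded momentum support have a unique maximal development with finite speed of propagation. The solution depends continuously on the data, and the local existence time is controlled by finitely many of their derivatives.

\begin{prop}\label{Ploc}
Regular data launch a solution in Gaussian coordinates on a short time interval, with regular slices and smooth streams, and $\mathcal N$ is continuous. If $\mathcal N\le\ve\ll1$ on $[0,T_*)$ and $T_*<\infty$, this solution extends beyond $T_*$.
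\end{prop}
\begin{proof}
Bounded geometry makes the local existence time uniform. The Gaussian coordinates and the streams are obtained from ordinary differential equations. At each higher order of differentiability, the transport, elliptic and hyperbolic estimates of Section~\ref{S3} are linear in the highest norm. By Gr\"onwall's lemma all these norms stay bounded on $[0,T_*)$. So do the derivatives of the $f_i$, which solve linear transport equations. We can therefore restart at $T_*$.
\end{proof}

\section{Estimating the matter and the second fundamental form}\label{S3}
\begin{lem}\label{Ltr}
Let $(\mathcal D+c)X=Y$, where $c\in\{0,1\}$ and $\mathcal D$ may be replaced by $\nabla_T$. For $j\le11$,
\[
\|X(T)\|_j\lesssim e^{-(c-C\ve)T}\|X(0)\|_j+\int_0^Te^{-(c-C\ve)(T-s)}\|Y(s)\|_j\,ds .
\]
\end{lem}
\begin{proof}
The commutator $[\mathcal D,\nabla]$ has the coefficients $\Sigma$, $\nabla\hat P$, $\nabla\Sigma$ and $\operatorname{Riem}[g]*\hat P$. Hence $\|[\mathcal D,\nabla^l]X\|_0\lesssim\ve\|X\|_j$ for $l\le j$. Integrate $\sum_{l\le j}|\nabla^lX|^2$ against a cutoff of the distance from a point moving with the flow. The operator $\mathcal D$ maps this cutoff to $O(\ve)$, and the volume form changes at the rate $O(\ve)$. Now apply Gr\"onwall's lemma to the supremum over all such points.
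\end{proof}

\begin{prop}\label{Pmat}
On $[0,T_*]$ we have $\mathcal N\lesssim\delta+\ve^2+\sup\mathcal E$ and
\begin{equation}\label{dens}
\sum_i\int\|N\|_{11}\,d\lambda\lesssim\delta^2e^{C\ve T}.
\end{equation}
\end{prop}
\begin{proof}
Estimate \eqref{dens} follows from \eqref{stream} and Lemma~\ref{Ltr}. By \eqref{converse}, \eqref{riccati} and \eqref{stream}, the same lemma gives the required bound for $\|\Sigma\|_{10}$ and $\|P\|_{11}$. It remains to gain one derivative.

The trace of \eqref{riccati} reads
\[
(\partial_T+1)\tr\Sigma=-|\Sigma|^2-\Ric[\mathbf h](S,S).
\]
The right-hand side is $O(\ve^2)$ in $\|\cdot\|_{11}$, so $\|\tr\Sigma\|_{11}\lesssim\delta+\ve^2$. The Codazzi equations are then an elliptic system which bounds $\|\Sigma\|_{11}$. The Gauss equation bounds $\|\Ric[g]+2g\|_{10}$.

For a stream let $\theta=tD_a\bu^a-3$. The Raychaudhuri equation is
\[
\bu(D_a\bu^a)=-D_a\bu^bD_b\bu^a-\Ric[\mathbf h](\bu,\bu)+q_i(F^{ab}D_a\bu_b-J_b\bu^b).
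\]
The tensor $tD\bu-(I+\bu\otimes\bu)$ is a smooth function of $P,\nabla P,\Sigma,E,B$ which vanishes with them. Since $F$ is antisymmetric, we get
\[
(\mathcal D+1)\theta=O(\ve^2),\qquad\theta=\dv P+\tr\Sigma+O(\ve^2)\qquad\text{in }\|\cdot\|_{11}.
\]
The closed two-form $d\bu^\flat+q_iF$ annihilates $\bu$, so it is Lie transported. Its restriction to a slice is $t\omega$, where $\omega=dP^\flat+q_i{\star}B$. Thus $(\mathcal D+1)\omega=(\Sigma,\nabla\hat P)*\omega$, which is $O(\ve^2)$ in $\|\cdot\|_{11}$. Lemma~\ref{Ltr} now controls $\dv P$ and $\curl P$ in $\|\cdot\|_{11}$, and hence $\|P\|_{12}$.
\end{proof}

On time intervals of bounded length, the standard energy estimate suffices.

\begin{lem}\label{Lball}
Let $0\le\rho\le T\le T_*$, and let $\ve$ be small in terms of $\rho$. Then, with $C$ independent of $\rho$,
\[
\int_{\mathcal B_1(x)}e(T)\,dx\le Ce^{-2\rho}\int_{\mathcal B_{\rho+3}(x)}e(T-\rho)\,dx+C(\rho)\ve^3 .
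\]
\end{lem}
\begin{proof}
Let $X$ be the electric part plus $i$ times the magnetic part of the Weyl tensor or of $F$. The Bianchi and Maxwell equations give
\[
(\nabla_T+1)X\pm i\curl X=O(\ve^2),\qquad\dv X=O(\ve^2).
\]
The same equations hold in $\|\cdot\|_0$ for $\nabla_T^jX$, with $j\le10$ and $j\le11$ respectively. The symbol of $\curl$ has norm one. Integrating over a truncated cone of slope $1+C(\rho)\ve$ proves the inequality for $\sum_j|\nabla_T^jX|^2$, with $\mathcal B_2(x)$ on the left. Interior div--curl estimates recover the spatial derivatives.
\end{proof}

\section{Control of the null geometry}\label{S4}
\subsection{A horospherical null foliation}
For a spatial unit vector field $\xi$ put $\ell=S+\xi$ and $L=S-\xi$. Let $H$ be the bundle of spatial vectors orthogonal to $\xi$. From now on, vectors in $H$ are called \emph{horizontal} and vectors in $\mathbb R\ell\oplus H$ \emph{tangential}. Projecting $\nabla$ and $\nabla_T$ to $H$ defines a connection $\sn$, which differentiates in all four directions. We write $\sn^H$ for its horizontal part. Set
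\[
a=\langle\Sigma\xi,\xi\rangle,\quad b=(\Sigma\xi)^H,\quad\sigma=\Sigma^H,\quad
\chi=I+\sigma+\nabla\xi|_H,\quad\zeta=\nabla_T\xi .
\]
At $T=T_*$ take $v$ from Lemma~\ref{Lbus} and $\xi=-\nabla v$. Extend both to the past by
\begin{equation}\label{geod}
\nabla_T\xi+\nabla_\xi\xi+b=0,\qquad\ell v=0 .
\end{equation}
For horizontal $X$, \eqref{conn} gives
\begin{gather}
D_\ell\ell=(2+a)\ell,\qquad D_S\ell=\ell+\zeta,\qquad D_X\ell=\chi X+\langle b,X\rangle\ell,\label{Dl}\\
\begin{gathered}
[S,\ell]=\zeta-b-a\xi,\qquad[\ell,X]=\sn_\ell X+(I-\chi)X,\\
[S,X]=\sn_SX-\sigma X-\langle\zeta+b,X\rangle\xi .
\end{gathered}\label{comm}
\end{gather}
The flow of $\ell$ thus preserves $H$, and $Xv=0$ at all times. The level sets of $v$, which we call \emph{sheets}, are null hypersurfaces generated by $\ell$, and $\chi$ is symmetric. Let $dA$ be the $g$-area form of their time slices, and let $\Omega=Sv=-\xi v>0$. Then $dx=\Omega^{-1}dv\,dA$, and \eqref{comm} yields
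\begin{equation}\label{Om}
\ell\log\Omega=-a,\qquad\sn^H\log\Omega=-\zeta-b,\qquad\ell\log(e^{2T}dA)=\tr\chi .
\end{equation}
Computing the curvature from \eqref{Dl} and \eqref{comm}, we find
\begin{subequations}
\begin{align}
\sn_\ell\chi&=(2+a)\chi-\chi^2+(\mathbf R(\ell,\cdot)\ell)^H,\label{s1}\\
\sn_\ell\zeta&=\zeta+\chi(b-\zeta)+(\mathbf R(\ell,S)\ell)^H,\label{s2}\\
\sn_S\chi&=\sn^H\zeta-\chi\sigma+\zeta\otimes\zeta+(\mathbf R(S,\cdot)\ell)^H.\label{s3}
\end{align}
\end{subequations}

\begin{lem}\label{Lnull}
The solution of \eqref{geod} exists on $[0,T_*]\times M$. Let $\Gamma$ denote the collection of the $\sn^j(\chi,\zeta)$ with $j\le4$. Then $|\Gamma|\lesssim\ve$ and $\tr\chi\ge-C\ve e^{-(T_*-T)}$.
\end{lem}
\begin{proof}
The solution exists as long as $\nabla\xi$ is bounded, and $|\Gamma|\lesssim\ve$ at $T_*$. Commuting \eqref{s1} and \eqref{s2} by means of \eqref{comm} gives
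\begin{equation}\label{Gam}
\sn_\ell\Gamma=\Lambda\Gamma+O\big((\ve+|\Gamma|)|\Gamma|\big)+\sn^{\le4}\big(\mathbf R(\ell,\cdot)\ell,\ \mathbf R(\ell,S)\ell\big)^H.
\end{equation}
Here $\Lambda\ge1$ is a constant diagonal matrix, because each horizontal derivative raises the coefficient by one. The last term is $O(\ve)$, so integration to the past proves the first bound. The null energy condition and \eqref{s1} give $\ell\tr\chi\le(2+a)\tr\chi$, which proves the second.
\end{proof}

Let $\mathcal Q_\rho(z)$ denote the balls of $dT^2+g$. On such a ball, $(g,\xi)$ is $C(\rho)\ve$-close in $C^1$ to the time-independent model
\begin{equation}\label{model}
g=y^{-2}(dx_1^2+dx_2^2+dy^2),\qquad\xi=y\partial_y,
\end{equation}
whose sheets are the level sets of $T-\log y$. Statements about regions of bounded size will be read off from this model.

\subsection{Null components}
Choose spin frames $(o,\iota)$ with $o\bar o=L/(\sqrt2t)$ and $\iota\bar\iota=\ell/(\sqrt2t)$. Let $u_n^{\alpha\beta}$ be the rescaled component of $U_n$ in which $\alpha$ indices are contracted with $\iota$, $\beta$ indices with $\bar\iota$, and the others with $o,\bar o$. It is a section of a power of the complex line bundle $H$. For the undifferentiated fields we also write $\Psi_\alpha$ and $\phi_\alpha$.

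The \emph{signature} of $u_n^{\alpha\beta}$ and of its conjugate is $\alpha+\beta$. We give $\sigma$ signature $0$, the vectors $b,\zeta$ signature $1$, and $a,\chi$ signature $2$. These five quantities have dimension $0$. Signatures and dimensions add in products, and \emph{even} and \emph{odd} refer to the signature. A quantity is \emph{good} if its signature is positive. The \emph{bad} ones are $\sigma$ and $Y_n=u_n^{00}$. Let $\eg$ be the part of $e$ formed by the good components.

A component of dimension $d$ and signature $s$ has boost weight $d-s$. Therefore \eqref{exact} is homogeneous in the signature. For $u=u_n^{\alpha\beta}$ and $s=\alpha+\beta$, we obtain from \eqref{exact}, \eqref{Dl} and $L=2S-\ell$ that
\begin{subequations}\label{der}
\begin{align}
\sn_Lu&=\sqrt2\,u_{n+1}^{\alpha\beta}+(2n+4-s)u+a*u+\zeta*u^-+(b,\zeta)*u^++Q_s,\label{dL}\\
\sn^Hu&=\big(u_{n+1}^{\alpha+1,\beta},u_{n+1}^{\alpha,\beta+1}\big)+b*u+\chi*u^-+(2I+2\sigma-\chi)*u^++Q_{s+1},\label{dH}\\
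\sn_\ell u&=\sqrt2\,u_{n+1}^{\alpha+1,\beta+1}+su+a*u+b*u^++Q_{s+2}.\label{dl}
\end{align}
\end{subequations}
Here $u^\pm$ are components of $U_n$ of signature $s\pm1$, and $Q_s$ is a component of $Q$ of signature $s$. The pair in \eqref{dH} refers to the two complex null directions of $H$. The curvature of $\sn$ consists of good components of $\mathbf R$ and of terms containing $\chi$ or $\zeta$.

\begin{rem}[Reduction rule]\label{red}
Let $u_n^{\alpha\beta}$ be even and good, and not a component of $\Psi$ or $\phi$ itself. Apply \eqref{dH} at order $n-1$, or \eqref{dl} if both $\alpha$ and $\beta$ are maximal. This writes $u_n^{\alpha\beta}$ as a tangential derivative of a good component of $U_{n-1}$, plus matter terms, plus even good monomials of dimension at most $n+2$ whose factors have order at most $n-1$. The only even good quantities which cannot be reduced in this way are
\[
\mathbf G=(\Psi_2,\Psi_4,\phi_2,\chi,a).
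\]
For $u_n^{11}$, conservation of spin weight shows that the only linear monomial is a multiple of $u_{n-1}^{11}$. Since $\Psi$ and $\phi$ have no such component, iteration gives
\begin{equation}\label{u11}
u_n^{11}=\sn^H\Big(\sum_{j<n}c_ju_j^{10}\Big)+\text{nonlinear even good monomials}+\text{matter terms}.
\end{equation}
\end{rem}

\subsection{The Carleson norm}
Fix $1\le T_1\le T_*$ and restrict everything to $[0,T_1]\times M$. For $z=(T,x)$ let $z_s=(T-s,x)$, and let $z^s$ be the image of $z$ under the flow of $\ell$ for time $s$. These flows are stopped at $T=0$ and $T=T_1$.

Let $\Delta_R$ be an intrinsic disc of radius $R$ in the slice $T=T_0$ of a sheet. Its \emph{shadow} $\sh_R$ is the union of the past generators issuing from it. We set
\[
d\nu=e^{2(T-T_0)}dA\,dT,\qquad\car f=\sup_{\Delta_1}\int_{\sh_1}|f|\,d\nu,
\]
where the supremum runs over all sheets and all $T_0\le T_1$. By \eqref{Om} and Lemma~\ref{Lnull}, $e^{2T}dA$ grows at most by a fixed factor along past generators. In particular, for fixed $R\ge1$ and small $\ve$, every time slice of $\sh_R$ has weighted area $\lesssim R^2$. By \eqref{comm}, the flow of $\ell$ contracts horizontal vectors at the rate $1+O(\ve)$.

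The local size of the good components is measured by
\[
\gamma(z)^2=\int_{\mathcal Q_1(z)}\eg\,dx\,dT+\ve^2\big(e^{-T/5}+e^{-(T_1-T)/5}\big).
\]

\begin{defn}
An \emph{envelope} with constants $(K,A)$ is a function $\env$ such that
\begin{enumerate}
\item[(E1)] $K^{-1}\gamma\le\env\le K\ve$;
\item[(E2)] $\env\le K\env(z)$ on $\mathcal Q_1(z)$;
\item[(E3)] $\env(z_s)+\env(z^s)\le Ke^{s/10}\env(z)$ for $s\ge0$;
\item[(E4)] $\car{\env^2}\le A\ve^2$.
\end{enumerate}
\end{defn}

Until the end of Section~\ref{S6} we assume that an envelope is given. The constants $C$ and $\lesssim$ may then depend on $K$, but not on $A$. Envelopes are constructed in Section~\ref{S7} by induction on $T_1$. Note that the matter terms in \eqref{crude} are $O(\env^2)$.

\subsection{Pointwise estimates}
We call a quantity \emph{flat} if it is bounded, has bounded first derivatives, and its tangential derivatives are $O(\env)$.

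\begin{lem}\label{Lgood}
\begin{enumerate}
\item[(a)] The good components of order at most $7$ and the $\sn^j(\chi,\zeta,a,b)$, $j\le4$, are $O(\env)$. The tensor $\sigma$ is flat.
\item[(b)] The first derivatives of good components of order $n$ and the tangential derivatives of $Y_n$ are $O(\env)$. This holds pointwise if $n\le6$ and in $L^2(\mathcal Q_1(z))$ if $n\le9$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\mathsf M<\infty$ be the supremum of $\env^{-1}|X|$, where $X$ runs over $\Gamma$ and the good components of order at most $7$. Differentiate such a component up to three times using \eqref{der}. Each resulting term is a matter term, or contains a good component of order at most $10$, or contains a factor of $\Gamma$. In $L^2(\mathcal Q_1(z))$ the linear terms are $O(\gamma)$, and by \eqref{crude} the nonlinear ones are $O(\ve(1+\mathsf M)\env)$. The embedding $H^3\subset L^\infty$ in four dimensions bounds the component by $C(1+\ve\mathsf M)\env$.

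The last term of \eqref{Gam} obeys the same bound. Integrating \eqref{Gam} from $T_1$ and using (E1) and (E3) gives $|\Gamma|\lesssim(1+\ve\mathsf M)\env$. Hence $\mathsf M\lesssim1$, and (b) follows from \eqref{der}.

The components of \eqref{riccati} have the form
\begin{align*}
(\sn_S+1)(a,b)&=\text{good components of }\mathbf R+\Sigma*(a,b,\zeta),\\
(\sn_S+1)\sigma&=\text{components of }\mathbf R-\sigma^2+b*(b,\zeta).
\end{align*}
Differentiate the first equation up to four times, and the second once in a tangential direction. By \eqref{comm}, the resulting quantities $X$ satisfy $(\sn_S+1)X=O(\ve|X|+\env)$. Integration from $T=0$, with (E1) and (E3), completes the proof.
\end{proof}

\subsection{The divergence structure}
For a tangential vector field $V=V^0\ell+V^H$, possibly with values in a horizontal tensor bundle, put $\tdiv V=\sn_\ell V^0+\sn^H\!\cdot V^H$. We write $X\equiv0$ if
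\[
X=\tdiv V+O(\env^2/\ve)\qquad\text{with}\quad|V|+|\sn V|\lesssim\env .
\]
This property is preserved under multiplication by flat quantities.

\begin{prop}\label{Pdiv}
We have $\mathbf G\equiv0$, $\xi a\equiv0$ and $\xi\xi a\equiv0$.
\end{prop}
\begin{proof}
Eliminating the component of higher order between \eqref{dL} and \eqref{dH} gives the Bianchi and Maxwell equations along $L$:
\begin{gather*}
(\sn_L+4)\Psi_2=c\,\sn^H\Psi_1+\dots,\qquad
(\sn_L+2)\Psi_4=c\,\sn^H\Psi_3+\dots,\\
(\sn_L+2)\phi_2=c\,\sn^H\phi_1+\dots .
\end{gather*}
Here $c$ stands for constants, and the dots for matter terms and nonlinear even good monomials with factors of order at most $0$. From \eqref{s3}, \eqref{s1} and \eqref{riccati} we get
\[
(\sn_L+2)\chi=2\sn^H\zeta+c*\Psi_2+\dots,\qquad(S+1)a=c\operatorname{Re}\Psi_2+\dots .
\]
We substitute $L=2S-\ell$ and apply the reduction rule. Monomials with two good factors are $O(\env^2)$. Flat coefficients can be moved inside tangential derivatives at the same cost. The result is
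\begin{equation}\label{Geq}
\sn_S\mathbf G+\mathbb A\mathbf G=\tdiv V'+O(\env^2),\qquad|V'|+|\sn V'|\lesssim\env .
\end{equation}
The matrix $\mathbb A$ is flat. It differs by $O(\ve)$ from a constant triangular matrix with eigenvalues $1$ and $2$, so the propagator of $\sn_S+\mathbb A+O(\ve)$ over a time $s$ is $O(e^{-3s/4})$.

Define $V$ by $V|_{T=0}=0$ and
\[
\sn_SV+\mathbb AV-\sigma V^H=V',
\]
where $\sigma$ acts on the vector index. By (E3), applied to this equation and to its first derivatives, $|V|+|\sn V|\lesssim\env$. By \eqref{comm} and Lemma~\ref{Lgood},
\[
\sn_S\tdiv V=\tdiv(\sn_SV-\sigma V^H)+O(\env^2).
\]
Hence $X=\mathbf G-\tdiv V$ satisfies $\sn_SX+\mathbb AX=O(\env^2)$, and $X=O(\ve)$ at $T=0$. By (E1) and (E3),
\[
|X|\lesssim\ve e^{-3T/4}+\env^2\lesssim\env^2/\ve .
\]
This proves $\mathbf G\equiv0$.

By \eqref{riccati} and \eqref{der}, $Sa$ and $SSa$ are, up to $O(\env^2)$, sums of even good monomials with factors of order at most $1$. The reduction rule gives $Sa\equiv0$ and $SSa\equiv0$. Finally,
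\[
\xi a=\ell a-Sa,\qquad\xi\xi a=\ell(\xi a-Sa)-[S,\ell]a+SSa,
\]
and $[S,\ell]a=O(\env^2)$.
\end{proof}

\section{Control of the frequency shift}\label{S5}
Fix $s_0\ge20$ and $R\ge1$. The constants $C_*$, $\lesssim_*$ and $O_*$ may depend on $K,A,s_0,R$, and $\ve$ is small in terms of all of these.

Consider concentric discs with centre $z_0$ at time $T_0$. We replace $v$ by an increasing function of $v$, so that $v(z_0)=0$ and $\Omega=1$ on the integral curve of $\xi$ through $z_0$. Let $\pi$ be the projection onto the sheet $\{v=0\}$ along the integral curves of $\xi$, and let $\partial=-\Omega^{-1}\xi$, so that $\partial v=1$. Put
\[
Z_j=\partial^j\log\Omega\quad(j=0,1,2),\qquad\Theta=\int_{-4s_0}^{4s_0}|Z|^2\,dv .
\]
The integral is taken along the fibres of $\pi$, so $\Theta$ is a function on $\{v=0\}$. On the segment of integration we have $|Z_0|+|Z_1|\le C\sqrt\Theta$.

\begin{lem}\label{LTheta}
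Where $\Theta\le1$, we have $|\sn^H\Theta|+|\ell\Theta|\lesssim_*\env$ and
\[
\ell\Theta=\tdiv V+O_*(\env^2/\ve)\qquad\text{with}\quad|V|\lesssim_*\env .
\]
\end{lem}
\begin{proof}
For horizontal $X$, \eqref{comm} and \eqref{Om} give
\begin{equation}\label{pcomm}
[\ell,\partial]=\Omega^{-1}(b-\zeta),\qquad[\partial,X]=\sn_\partial X-\Omega^{-1}(I+\sigma-\chi)X .
\end{equation}
Applying $\partial$ to \eqref{Om} once and twice, we find $|\sn^HZ|\lesssim\env$ and $\ell Z_j=-\partial^ja+O(\env^2)$. Here
\[
\partial a=-\Omega^{-1}\xi a,\qquad\partial^2a=\Omega^{-2}\xi\xi a+\Omega^{-1}Z_1\xi a .
\]
So all tangential derivatives of $Z$ are $O(\env)$, and Proposition~\ref{Pdiv} yields
\[
\ell|Z|^2=\tdiv\widetilde V+O\big((1+|Z_2|)\env^2/\ve\big),\qquad
|\widetilde V|+|\sn^H\widetilde V|\lesssim(1+|Z_2|)\env .
\]

We transfer this identity to $\{v=0\}$. Let $\tilde\ell$ be the vector field which commutes with $\partial$ and equals $\ell$ on $\{v=0\}$. By \eqref{pcomm}, $\ell-\tilde\ell$ is horizontal and $O_*(\env)$. The logarithm of the area Jacobian of $\pi$ has the $\partial$-derivative $-\Omega^{-1}\tr(I+\sigma-\chi)$, so its horizontal gradient is $O_*(\env)$. Consequently $\pi_*$ commutes with $\ell$ and $\tdiv$ in the identity above, up to $O_*((1+|Z_2|)\env^2)$. Integration in $v$ proves the lemma.
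\end{proof}

Fix $\eta>0$ with $\eta s_0\ll1$. On $\sh_{5R}$ define
\[
\psi=(\Theta-\eta^2)_+^2,\qquad\tau(z)=\int_0^{T_0-T(z)}\psi(z^s)\,ds .
\]
The function $\tau$ is a clock which runs along a past generator while the frequency shift is not small. Let $\hat\psi(z)$ be the supremum of $\psi1_{\{\tau\le2\}}$ over the points of $\sh_{2R}$ at distance at most $1$ from $z$ within the sheet.

\begin{prop}\label{Pstop}
\begin{enumerate}
\item[(a)] If $\tau(z)\le5$, then $|\sn^H\tau(z)|\lesssim_*\env(z)$, and $|Z_0|+|Z_1|\le C\eta$ on $\mathcal Q_{2s_0}(z)$ with an absolute constant $C$.
\item[(b)] $\int_{\sh_{4R}}\hat\psi\,d\nu\lesssim_*\ve$.
\item[(c)] $\int_{\sh_R\cap\{\tau\ge1/2\}}f\,d\nu\lesssim_*\ve\car f$ for all $f\ge0$.
\end{enumerate}
\end{prop}
\begin{proof}
(a) Since $\Theta(z_0)=0$, Lemma~\ref{LTheta} gives $\Theta\lesssim_*\ve$ on $\Delta_{5R}$. Along a generator, $\Theta$ needs a time $\gtrsim_*\ve^{-1}$ to pass from $2\eta^2$ to $3\eta^2$. During that time $\tau$ would exceed $5$. Hence $\Theta\le3\eta^2$ on $\{\tau\le5\}$, and $\Theta\le4\eta^2$ within any fixed distance of this set. This gives the bound on $Z_0$ and $Z_1$. Because $\ell\tau=-\psi$ and the flow contracts horizontal vectors,
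\[
|\sn^H\tau(z)|\lesssim_*\int_0^\infty e^{-s/2}\env(z^s)\,ds\lesssim\env(z).
\]

(b) Let $\kappa_1$ be a cutoff which is constant along generators, equals $1$ on $\Delta_{4R}$ and is supported in $\Delta_{5R}$. Then $|\sn^H\kappa_1|\lesssim e^{-(T_0-T)/2}$. Put $\kappa_2=\kappa_1(4-\tau)_+$ and $X=\kappa_2(\Theta-V^0)$, with $V$ from Lemma~\ref{LTheta}. Integrating $\ell X$ and using \eqref{Om} and (E4), we get
\begin{align*}
\int(\ell\kappa_2)(\Theta-V^0)\,d\nu={}&\Big[\int Xe^{2(T-T_0)}dA\Big]_{T=0}^{T=T_0}-\int X\tr\chi\,d\nu\\
&+\int V^H\!\cdot\sn^H\kappa_2\,d\nu+O_*(\ve).
\end{align*}
The boundary terms are at most $C_*\ve$, since $\Theta\ge0$ at $T=0$. The next term is at most $C_*\ve$ by the lower bound for $\tr\chi$ and by $V^0\tr\chi=O_*(\env^2)$. The last integral is $O_*(\ve)$ by (a). On the left, $\ell\kappa_2=\kappa_1\psi1_{\{\tau<4\}}$, and $\Theta-V^0\ge\eta^2/2$ where $\psi>0$. Thus
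\[
\int_{\sh_{4R}}\psi1_{\{\tau<4\}}\,d\nu\lesssim_*\ve .
\]
By Lemma~\ref{LTheta} and (a), $\hat\psi\le(2\psi+C_*\env^2)1_{\{\tau\le3\}}$. This proves (b).

(c) We have
\[
1_{\{\tau\ge1/2\}}(z)\le2\int_0^{T_0-T(z)}(\psi1_{\{\tau\le1\}})(z^s)\,ds .
\]
Insert this and fix the time $T'$ of $z^s$. Cover the slice $T'$ of $\sh_R$ by discs of radius $1/2$ with bounded overlap. The integral of $f\,d\nu$ over the shadow of each disc is at most $e^{2(T'-T_0)}\car f$. The total is therefore at most $C\car f\int\hat\psi\,d\nu$.
\end{proof}

\section{Energy estimates}\label{S6}
\subsection{The energy current}
We decompose vector fields as $\bj=\bj^0\ell-\bj^1\xi+\bj^H$, so that $\bj^1=-\langle\bj,\ell\rangle$. Let $\Div\bj=t^2D_a(t^{-2}\bj^a)$ and $d\mu=e^{2(T-T_0)}dx\,dT$. For a function $w$ of compact spatial support,
\begin{equation}\label{ident}
\int_{T=T_0}w\bj^0dx=e^{-2T_0}\int_{T=0}w\bj^0dx+\int_{0\le T\le T_0}\big(\bj(w)+w\Div\bj\big)\,d\mu .
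\end{equation}

For $U=U_n$, contract each index of $U$ with the corresponding index of $\bar U$ by means of a vector $X$. This gives a form $\mathcal P_U(X)$ of degree $2n+4$, and for $X=S$ a Hermitian product $(\cdot,\cdot)_S$. Let $\bj_U$ be $t^2$ times the gradient of $\mathcal P_U$ at $X=S$, normalized by a constant so that $\bj_U^0=|U|^2$. The form $\mathcal P_U(x_0L+x_1\ell)$ is a positive combination of the terms
\[
x_0^{2n+4-\alpha-\beta}x_1^{\alpha+\beta}|u_n^{\alpha\beta}|^2 .
\]
Hence $\bj_U^1$ is a positive definite form in the good components of $U$.

If $U$ is neither $\Psi$ nor $\phi$, let $U'=U_{n-1}$ and $\mathbf k_U^a=t^2\operatorname{Re}(D^aU',U')_S$. Otherwise let $\mathbf k_U=0$. The total current is
\[
\bj=\sum_{n\le10}\ \sum_{U=U_n^{\rm W},\,U_n^{\rm F}}\lambda_0^n\,(\bj_U-c_U\mathbf k_U),
\]
where the $c_U$ are fixed in the next lemma and $\lambda_0>0$ is a small absolute constant. The current does not depend on $\xi$. By \eqref{exact}, $\bj^0$ is comparable to $e$ up to matter terms. The part $\bj^H$ is odd.

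\begin{defn}
A monomial in the null quantities of order at most $10$ is \emph{admissible} if it is even and good, has at least three factors, has dimension at most $25$, and contains at most one bad factor of order $10$.
\end{defn}

\begin{lem}\label{Lcur}
For suitable constants $c_U$, the expression $\Div\bj+23a\bj^0$ is a sum of admissible monomials and of matter terms with at least one further factor.
\end{lem}
\begin{proof}
Since $DS=I+\Sigma$, the divergence of $\bj_U$ consists of terms containing a divergence of $U$, and of the Hessian of $\mathcal P_U$ contracted with $I+\Sigma$. The trace of this Hessian vanishes if $U$ has no primed index. Otherwise it is a constant multiple of $(U_c,U^c)_S$, where one primed and one unprimed index are combined into the vector index $c$.

The divergence of $\mathbf k_U$ consists of $(D_cU',D^cU')_S$ and of terms containing $\Box U'$, a divergence of $U'$, or $\Sigma$. By \eqref{exact} we can choose $c_U$ so that the quadratic terms cancel. What remains is at least cubic and has dimension at most $2n+5$.

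A remaining term in which $k$ slots are filled with $S=(L+\ell)/2$ has dimension $k+2$. If it contains neither $a$ nor $b$, its monomials have boost weights $k,k-2,\dots$, and thus signatures $2,4,\dots$. The monomials containing $a$ or $b$ are good, and they are even by invariance under $-1$ on $H$.

It remains to find the monomials with two bad factors of order $10$. Write $Y^{\rm W},Y^{\rm F}$ for the two bad components of that order. When only $Y$ is present, $\mathcal P_U(X)$ is a multiple of $|Y|^2\langle\ell,X\rangle^{24}$. The term with $\Sigma$ therefore contributes $-23a|Y|^2$, which cancels against $23a\bj^0$.

In the terms containing a divergence of $U$, the factor $\bar Y$ is multiplied by
\[
D_{11'}u^{00}-D_{01'}u^{10}\qquad\text{or}\qquad D_{11'}u^{00}-D_{10'}u^{01},
\]
where the symbols denote components of $DU$. We compute modulo monomials without a bad factor of order $10$. An outer derivative other than $D_{00'}$ cannot create such a factor from terms of lower order. We may therefore ignore the symmetrization in $U$. The two expressions then differ by a commutator $[D_{01'},D_{10'}]$ acting on a field of order $9$, so they agree. After commuting derivatives, they become
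\[
D_{00'}^{10}\big(D_{11'}\Psi_0-D_{01'}\Psi_1\big)\qquad\text{and}\qquad
D_{00'}^{10}\big(D_{11'}D_{00'}\phi_0-D_{01'}D_{00'}\phi_1\big)
\]
for $U^{\rm W}$ and $U^{\rm F}$ respectively.

We read off the brackets from the Newman--Penrose equations \cite[Ch.~7]{St}. The Bianchi identity for the first bracket contains $-D_{00'}\Phi_{02}$, with $\Phi_{02}=\phi_0\bar\phi_2$. The Maxwell equation for $D_{11'}\phi_0$ contains $\sigma_{\rm NP}\phi_2$, and the spin coefficient obeys $D_{00'}\sigma_{\rm NP}=\Psi_0+\dots$. So the only terms in the brackets with a bad factor of order $0$ are $-\bar\phi_2D_{00'}\phi_0$ and $\phi_2\Psi_0$. Their joint contribution to $\Div\bj$ is a multiple of
\[
\operatorname{Re}\big(-\bar Y^{\rm W}\bar\phi_2Y^{\rm F}+\bar Y^{\rm F}\phi_2Y^{\rm W}\big)=0 .\qedhere
\]
\end{proof}

\subsection{The weight}
Let $T_0\ge1$ and keep the notation of Section~\ref{S5}. Let $\kappa_0$ be a cutoff on $\{v=0\}$ which is constant along generators, equals $1$ on $\Delta_R$ and is supported in $\Delta_{2R}$. Let $\vartheta$ be a cutoff equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Choose a smooth $m\ge0$ supported in $[-s_0,11]$ such that
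\[
m=e^{-v/2}\ \text{ on }[1-s_0,10],\qquad m'\le-m/2\ \text{ for }v\ge1-s_0,
\]
and $m+|m'|\lesssim e^{s_0/2}$. We set
\[
\kappa=(\kappa_0\vartheta(\tau))\circ\pi,\qquad w=\kappa\,m(v)\,\Omega^{-23}.
\]
By Proposition~\ref{Pstop}(a), $\Omega=1+O(\eta)$ near $\supp w$, the first derivatives of $w$ are $O_*(1)$, and
\begin{equation}\label{ghost}
\partial w=\kappa\,\Omega^{-23}(m'-23Z_1m)\le-w/4\qquad\text{for }v\ge1-s_0 .
\end{equation}
By \eqref{pcomm}, $\pi$ multiplies horizontal lengths there by a factor comparable to $e^{-v}$. Put
\[
\varrho=(\psi1_{\{\tau\le2\}})\circ\pi+\env^2+\ve e^{-(T_0-T)/2}.
\]
Since $\ell-\tilde\ell=O_*(\env)$, we have
\begin{equation}\label{dkappa}
|\ell\kappa|\lesssim_*\varrho,\qquad|\sn^H\kappa|\le C_*\env+C(s_0)R^{-1}e^{-(T_0-T)/2}.
\end{equation}
Hence the tangential derivatives of $w$ and of $\partial w$ are $O_*(\env+\varrho/\ve)$. Cover $\supp w$ by unit balls $\mathcal Q$ with bounded overlap. By (E2), (E4) and Proposition~\ref{Pstop}(b),
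\begin{equation}\label{sums}
\sum_{\mathcal Q}\mu(\mathcal Q)\sup_{\mathcal Q}\env^2\lesssim_*\ve^2,\qquad
\sum_{\mathcal Q}\mu(\mathcal Q)\sup_{\mathcal Q\cap\supp w}\varrho\lesssim_*\ve .
\end{equation}

\subsection{Estimate for the borderline terms}
\begin{lem}\label{Ltri}
If $\mathfrak m$ is an admissible scalar monomial, then $|\int w\,\mathfrak m\,d\mu|\lesssim_*\ve^3$. The same holds with $\partial w$ or $\Omega\partial w$ in place of $w$ if no factor of $\mathfrak m$ has order $10$.
\end{lem}
\begin{proof}
A factor of order at least $7$ has dimension at least $9$, so there are at most two such factors. We estimate them in $L^2(\mathcal Q)$. All others are estimated pointwise, together with their first derivatives. By Lemma~\ref{Lgood}, a derivative of a good factor and a tangential derivative of a bad factor count as good.

By \eqref{crude} and \eqref{sums}, the following terms contribute $O_*(\ve^3)$:
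\begin{itemize}
\item products of at least three factors of which two are good, and matter terms with a further factor, since their integral over $\mathcal Q$ is $O(\ve\env^2)$;
\item products of at least three factors, multiplied by $\varrho/\ve$;
\item products of at least three factors, integrated over $T=0$ or $T=T_0$.
\end{itemize}
We call such terms negligible.

We may thus assume that $\mathfrak m$ has exactly one good factor, which is then even. Apply the reduction rule repeatedly, and finally Proposition~\ref{Pdiv}. This creates no factor of order $10$. The remainder $O(\env^2/\ve)$ is multiplied by at least two bad factors, so it is negligible as well. We are left with integrals
\[
\int w\,\mathfrak p\,\sn_XV\,d\mu .
\]
Here $X$ is tangential and $\mathfrak p$ is a product of at least two bad factors, at most one of which has order $10$. The quantity $V$ is a good component of order at most $9$, or satisfies $|V|+|\sn V|\lesssim\env$.

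By \eqref{Om}, tangential integration by parts with respect to $\mu$ produces only the coefficients $\tr\chi+a$ and $\zeta+b$, which are good. If $\mathfrak p$ has no factor of order $10$, one integration by parts leaves only negligible terms. This step uses only tangential derivatives of the weight, so it also proves the second assertion.

Otherwise, \eqref{dL} allows us to replace $Y_{10}$ by $\sn_LY_9/\sqrt2$, up to terms already treated. In
\[
\int w\,\mathfrak p'\,(\sn_LY_9)(\sn_XV)\,d\mu
\]
we integrate by parts along $X$. The only term which is not negligible contains $(\sn_X\sn_LY_9)V$. By \eqref{comm}, $[\sn_X,\sn_L]Y_9$ consists of tangential derivatives of $Y_9$ and of terms with a good coefficient. We may therefore exchange the two derivatives and integrate by parts along $L$. Every resulting bulk term contains $\sn_XY_9$ and one of $V,\sn_LV$, and is negligible.
\end{proof}

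\subsection{The weighted estimate}
\begin{prop}\label{Pen}
For $T_0\ge1$,
\begin{multline*}
\int_{T=T_0}we\,dx+\int_{|v|\le10}\kappa\,\eg\,d\mu\\
\le C(\delta^2+Ae^{-s_0}\ve^2)R^2+C(s_0)\ve^2R+C_*\ve^3 .
\end{multline*}
The constants $C$ and $C(s_0)$ do not depend on $A$ or $R$, and $C$ does not depend on $s_0$.
\end{prop}
\begin{proof}
We use \eqref{ident}. At $T=0$ we have $|\bj^0|\lesssim\delta^2$, and $dx$ is comparable to $e^{2v}dv\,\pi^*dA$. The initial term is therefore at most $C\delta^2R^2$. By \eqref{Om}, the bulk integrand equals
\[
w(\Div\bj+23a\bj^0)+\bj^0m\Omega^{-23}\ell\kappa+\bj^H\!\cdot\sn^Hw+\Omega\,\bj^1\partial w .
\]
The first term contributes $O_*(\ve^3)$ by Lemmas~\ref{Lcur} and~\ref{Ltri}. So does the second, by \eqref{dkappa} and \eqref{sums}. In the third, $\bj^H$ is odd, so the part $O_*(\env)$ of $\sn^Hw$ contributes $O_*(\ve^3)$. The last term of \eqref{dkappa} contributes at most $C(s_0)\ve^2R$.

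For the fourth term we need the flux of the correction. By \eqref{exact}, $\mathbf k_U^1$ consists of
\begin{itemize}
\item a multiple of $\operatorname{Re}(\bar Y_{n-1}u_n^{11})$,
\item products of a good component of order $n$ and one of order $n-1$,
\item matter terms, and admissible monomials without factors of order $10$.
\end{itemize}
In the first expression we insert \eqref{u11} and integrate by parts horizontally, using $\Omega\,dx=dv\,dA$. If the derivative falls on $\partial w$, we obtain errors of the kind just estimated. If it falls on $\bar Y_{n-1}$, then by \eqref{dH} we obtain, up to negligible terms, products of a good component of order at most $n$ and one of order less than $n$. With Lemma~\ref{Ltri} this gives
\[
\int\Omega\,\bj^1\partial w\,d\mu=\int\Omega\,\mathfrak q\,\partial w\,d\mu+O\big(C(s_0)\ve^2R+C_*\ve^3\big),
\]
where $\mathfrak q$ is a quadratic form in the good components. For small $\lambda_0$ the terms $\lambda_0^n\bj_U^1$ dominate, so $\mathfrak q$ is comparable to $\eg$. By \eqref{ghost}, the region $v\ge1-s_0$ has the favourable sign and yields the second term on the left of the claim.

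It remains to bound $e^{s_0/2}\int\eg\,d\mu$ over $\supp w\cap\{v\le1-s_0\}$. By (E1) it suffices to bound $e^{s_0/2}\int\env^2d\mu$ over the unit neighbourhood of this set in $\{T\le T_0\}$. For $z$ in that neighbourhood,
\[
\env(z)\lesssim e^{s_0/5}\env(\pi z).
\]
Indeed, if $T(z)\le T_1-s_0$, then $z$ lies at distance $O(1)$ from $((\pi z)^{s_0})_{s_0}$ by \eqref{model}, and (E2), (E3) apply. If $T(z)>T_1-s_0$, then (E1) suffices.

Since $\pi$ multiplies areas by about $e^{2s_0}$, the part lying over $\sh_{3R}$ contributes at most
\[
Ce^{s_0/2}e^{2s_0/5}e^{-2s_0}A\ve^2R^2\le CAe^{-s_0}\ve^2R^2 .
\]
The remaining part is empty unless $R\le C(s_0)$, and it lies in $T\ge T_0-C(s_0)$ because shadows expand to the past. It contributes at most $C(s_0)\ve^2$.
\end{proof}

\section{Total energy estimate}\label{S7}
\subsection{Construction of an envelope}
Put $\tn f=\car f+\sup|f|$.

\begin{lem}\label{Lshift}
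Assume that an envelope with constants $(K,A)$ exists, and let $\ve$ be small in terms of $K$, $A$ and $s_1\ge1$. For bounded $f\ge0$ and $0\le s\le s_1$, the functions
\[
f_s(z)=\int_{\mathcal Q_{10}(z_s)}f,\qquad f^s(z)=\int_{\mathcal Q_{10}(z^s)}f
\]
satisfy $\tn{f_s}+\tn{f^s}\le C(1+s)\tn f$, with $C$ independent of $K$, $A$ and $s_1$.
\end{lem}
\begin{proof}
In this proof $C$ is absolute. The supremum bounds are clear. Fix a unit disc with centre $z_0$, and apply Section~\ref{S5} with $R=1$ and $s_0=s_1+C$. By Proposition~\ref{Pstop}(c), the part of $\sh_1$ where $\tau\ge1/2$ contributes at most $C_*\ve\car{f_s}$ to $\int f_s\,d\nu$. The parts where $T\le s$ or $T\ge T_0-30$ contribute at most $C(1+s)\sup f$.

Let $\mathcal V$ be the union of the balls $\mathcal Q_{10}(z_s)$ over the remaining points $z$. By Fubini's theorem their contribution is at most
\begin{equation}\label{Vint}
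C\int_{\mathcal V}f\,e^{2(T+s-T_0)}dx\,dT .
\end{equation}
By Proposition~\ref{Pstop}(a), on $\mathcal V$ we have $\Omega=1+O(\eta)$ and $|v+s|\le C$.

Let $z'\in\mathcal Q_{10}(z_s)$, and compare the curves $(z')^\rho$ and $(z^\rho)_s$ as $\rho$ increases. Their time difference is constant. Their difference in $v$ stays bounded, because $\tau(z^\rho)\le1/2$. In the model \eqref{model}, each unit step contracts their horizontal separation by the factor $e^{-1}$, and the error of the model is $O_*(\ve)$. So the curves stay at distance at most $C$.

It follows that the intersection of $\mathcal V$ with each sheet lies in the shadow of one disc of radius $C$ at time $T_0-s-20$. Since $dx=\Omega^{-1}dv\,dA$, the integral \eqref{Vint} is at most $C\car f$. Taking the supremum over the discs and absorbing the finite quantity $C_*\ve\car{f_s}$ proves the claim for $f_s$.

Finally, $f^s(z)=f_0(z^s)$. On $\sh_1\cap\{T\le T_0-s\}$, the map $z\mapsto z^s$ takes values in $\sh_1$ and pushes $\nu$ forward to at most $C\nu$. Hence $\car{f^s}\le C\car{f_0}+Cs\sup f$.
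\end{proof}

\begin{lem}\label{Lrubio}
There is a constant $K_0$, depending only on the $q_i$, with the following property. If an envelope with constants $(K,A)$ exists and $\ve$ is small in terms of $K$ and $A$, then there is an envelope $\env'$ with first constant $K_0$ and
\[
\car{(\env')^2}\le K_0\big(\car{\gamma^2}+\ve^2\big).
\]
\end{lem}
\begin{proof}
Let $s_1$ be an integer and $\mathcal Tf=\sum_{n=0}^{s_1}(f_n+f^n)$. By Lemma~\ref{Lshift}, $\mathcal T$ has norm at most $\Lambda_1/2$, where $\Lambda_1=Cs_1^2$, both for $\tn\cdot$ and for the supremum norm. Put
\[
\gamma_*=\sum_{j\ge0}\Lambda_1^{-j}\mathcal T^j(\gamma^2),\qquad\env'(z)^2=\int_{\mathcal Q_1(z)}\gamma_* .
\]
Then $\gamma_*\ge\gamma^2$, $\mathcal T\gamma_*\le\Lambda_1\gamma_*$ and $\tn{\gamma_*}\le2\tn{\gamma^2}$. This gives $\env'\lesssim\ve$, and Lemma~\ref{Lshift} gives the Carleson bound.

Let $n\le s_1$, and let $z''$ be at distance at most $3$ from $z_n$ or $z^n$. For each $z'\in\mathcal Q_1(z)$, one of the balls in the definition of $\mathcal T\gamma_*(z')$ contains $\mathcal Q_2(z'')$. Therefore
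\[
\env'(z'')^2+\gamma(z'')^2\le C\Lambda_1\env'(z)^2 .
\]
The case $n=0$ gives (E1) and (E2). Iteration gives (E3) once $s_1$ is fixed so large that $(C\Lambda_1)^{1/s_1}\le e^{1/5}$.
\end{proof}

\begin{prop}\label{Penv}
There are $K$ and $A$, depending only on the $q_i$, such that for small $\ve$ an envelope with constants $(K,A)$ exists for every $T_1\in[1,T_*]$.
\end{prop}
\begin{proof}
We prove by induction, in unit steps of $T_1$, that there is an envelope with constants $(K_0,A_0)$, where $A_0\ge1$ is chosen below. For $T_1\le2$ the constant function $\ve$ will do, after increasing $K_0$ if necessary.

Suppose that the claim holds for $T_1-1$. Extend that envelope by zero and add $\ve e^{-(T_1-T)/10}$. This gives an envelope for $T_1$ with constants $K=CK_0$ and $A=CA_0$, so Sections~\ref{S4}--\ref{S6} apply.

We estimate $\int_{\sh_1}\gamma^2d\nu$, using the constructions of those sections with $R=10$. The explicit terms in $\gamma^2$ and the part where $T\ge T_0-1$ contribute at most $C\ve^2$. The part where $\tau\ge1/2$ contributes at most $C_*\ve\car{\gamma^2}$. For each remaining point $z$ we have $\kappa=1$ and $|v|\le10$ on $\mathcal Q_1(z)$. Proposition~\ref{Pen} thus gives
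\[
\car{\gamma^2}\le\big(C(s_0)+CA_0e^{-s_0}+C_*\ve\big)\ve^2 .
\]
We now apply Lemma~\ref{Lrubio}. Choose first $s_0$ with $K_0Ce^{-s_0}\le1/2$, then $A_0\ge2K_0(C(s_0)+2)$, and finally $\ve$ with $C_*\ve\le1$. The new envelope has constants $(K_0,A_0)$. None of these choices depends on $T_1$.
\end{proof}

\subsection{Estimate of the local energy}
\begin{prop}\label{Ptot}
For every $\theta_0>0$ there is an $\ve_0>0$ such that \eqref{boot} with $\ve\le\ve_0$ implies
\[
\mathcal E^2\le C\delta^2+\theta_0\ve^2\qquad\text{on }[0,T_*].
\]
The constant $C$ does not depend on $\theta_0$.
\end{prop}
\begin{proof}
Let $\rho$ be a large integer. For $T\le\rho+1$, Lemma~\ref{Lball}, applied down to the initial slice, gives $\mathcal E(T)^2\le C\delta^2+C(\rho)\ve^3$.

Let $T>\rho+1$ and $T_0=T-\rho$. We use the envelope of Proposition~\ref{Penv} with $T_1=T_*$, and choose $s_0$ anew. In the model \eqref{model}, the ball of radius $\rho+3$ about $(0,0,1)$ lies in
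\[
\{x_1^2+x_2^2\le2ye^{\rho+3},\ |\log y|\le\rho+3\}.
\]
So at time $T_0$ the ball $\mathcal B_{\rho+3}(x)$ is covered by slabs $\{|v|\le1\}\cap\pi^{-1}(\Delta_{R_j})$, $0\le j\le2\rho+6$. The $j$-th slab is centred at height $y=e^{j-\rho-3}$ and has radius $R_j=Ce^{\rho-j/2}\ge1$. On each slab the corresponding weight satisfies $w\gtrsim1$, since $\tau=0$ at $T_0$.

We have $\sum R_j^2\lesssim e^{2\rho}$ and $\sum R_j\lesssim e^\rho$. Lemma~\ref{Lball} and Proposition~\ref{Pen} therefore give
\[
\mathcal E(T)^2\le C\delta^2+\big(Ce^{-s_0}+C(s_0)e^{-\rho}+C(s_0,\rho)\ve\big)\ve^2 .
\]
Choose $s_0$, then $\rho$, and then $\ve_0$.
\end{proof}

\section{Global existence}\label{S8}
\subsection{Improving the bootstrap assumption}
By Propositions~\ref{Pmat} and~\ref{Ptot}, the assumption \eqref{boot} implies
\[
\mathcal N\le C_1\big(\delta+\ve^2+\sqrt{\theta_0}\,\ve\big),
\]
where $C_1\ge1$ is independent of $\theta_0$. We may assume $\mathcal N(0)\le C_1\delta$. Fix $\theta_0$ with $C_1\sqrt{\theta_0}\le1/8$ and put $\ve=8C_1\delta$. If $\delta_0$ is small, we obtain $\mathcal N\le\ve/2$. By Proposition~\ref{Ploc} and continuity, the solution exists for all $T\ge0$, and $\mathcal N\lesssim\delta$. Part (ii) of Theorem~\ref{thm} follows from the Sobolev inequality, \eqref{super} and \eqref{dens}.

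\subsection{Completeness}
The metrics $g(t)$ are complete and uniformly equivalent on bounded time intervals, so the slices are Cauchy hypersurfaces. Along an affinely parametrized future causal geodesic,
\[
\ddot t=-t\,(g+\Sigma)(\dot x,\dot x)\le0 .
\]
Thus $t$ reaches infinity only at infinite affine parameter. The spacetime is future causally complete, and hence it is the maximal future development. This proves (i).

\subsection{Decay rates on closed manifolds}\label{Sdecay}
Let $M$ be closed, and allow implicit constants to depend on the solution. Since $|\Sigma|\le C\delta$, the volume and the inverse injectivity radius of $g(T)$ are $O(e^{C\delta T})$. Up to such factors, the norms in $L^2(M)$ are equivalent to the uniformly local norms on the universal cover. By \eqref{dens}, the matter terms are $O(e^{-(1-C\delta)T})$.

The current $\bj$ descends to $M$. Apart from matter terms, its divergence is bounded pointwise by $C\delta e$. Hence \eqref{ident} with $w=1$ and Gr\"onwall's lemma give
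\[
\int_Me\,dx\lesssim e^{-2(1-C\delta)T}.
\]
By \eqref{exact}, $\|\mathbf R\|_{10}+\|(E,B)\|_{11}\lesssim e^{-(1-C\delta)T}$. Equation \eqref{riccati}, Lemma~\ref{Ltr} and the Gauss equation give the same rate, with a larger $C$, for $\|\Sigma\|_{10}$ and $\|\Ric[g]+2g\|_{10}$. As $\partial_Tg=2\Sigma$, the metric converges in $C^8$. The limit has $\Ric=-2g$ and is therefore hyperbolic. This completes the proof of Theorem~\ref{thm}.

\subsection{Open FLRW universes}
To prove Corollary~\ref{cor}, let $\mathsf a(t)$ be the scale factor of the background. Momenta decay like $\mathsf a^{-1}$ and the energy density is $O(\mathsf a^{-3})$. The Friedmann equation gives $\dot{\mathsf a}^2=1+O(\mathsf a^{-1})$ and $\mathsf a\to\infty$.

The EVMS is invariant under $(\mathbf h,F,f_i)\mapsto(c^{-2}\mathbf h,c^{-1}F,c^2f_i)$, where $f_i$ is regarded as a function of the orthonormal components of $p$. Apply this on a late slice $t=t_1$ with $c=\mathsf a(t_1)$. The rescaled background data have
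\[
\Ric[g]+2g=0,\qquad\Sigma=O(c^{-1}),\qquad r=O(c^{-1}),\qquad r^{3+l}|\nabla_p^lf_i|=O(c^{-1}).
\]
For large $t_1$ they satisfy \eqref{data} strictly, with as small a constant as we wish.

Now fix $t_1$ and use Cauchy stability up to that time on the universal cover. By homogeneity and finite speed of propagation it is uniform in space and independent of the manifold. Sufficiently small perturbations thus stay close to the background until $t_1$, and they satisfy the hypotheses of Theorem~\ref{thm} there. The theorem and the Gauss and Codazzi equations give the corollary.

\end{document}
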